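\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand*{\N}{\mathbb N}
\newcommand*{\Z}{\mathbb Z}
\newcommand*{\Q}{\mathbb Q}
\newcommand*{\R}{\mathbb R}
\newcommand*{\T}{\mathbb T}
\newcommand*{\Rat}{\T^d_{\Q}}
\newcommand*{\SL}{\mathrm{SL}}
\newcommand*{\Lip}{\mathrm{Lip}}
\newcommand*{\e}{\mathrm e}
\newcommand*{\diff}{\,\mathrm d}
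\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\begin{document}

\title[Borel type semigroups for toral automorphisms]{Borel type semigroups for toral automorphisms\\ and the Ruziewicz problem for affine groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the finitely additive measures on the Borel subsets of the $d$-torus that are invariant under $\SL_d(\Z)$, or under a finitely generated, strongly irreducible subgroup with a proximal element. Away from the rational points, any such measure is a multiple of Lebesgue measure. We deduce a positive answer to the Borel Ruziewicz problem for von Neumann's group $\R^2\rtimes\SL_2(\Z)$, and we show that bounded Borel sets in the plane with nonempty interior and equal area are equidecomposable under this group with Borel pieces. We also solve the Borel Ruziewicz problem for $\SL_2(\R)$ acting on the punctured plane. The main tool is a Borel--Cantelli lemma that produces paradoxical elements in a Borel type semigroup.
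\end{abstract}

\maketitle

\section{Introduction}

The question whether volume is determined by finite additivity and invariance is as old as the Lebesgue integral. Ruziewicz posed it for the bounded Lebesgue measurable sets, and the answer turned out to depend on the acting group. Banach~\cite{Banach} found exotic measures on the line and in the plane, where the isometry group is amenable. Margulis~\cite{Margulis80,Margulis82}, Sullivan~\cite{Sullivan} and Drinfeld~\cite{Drinfeld} proved uniqueness for spheres of dimension at least two and Euclidean spaces of dimension at least three. Von Neumann~\cite{vonNeumann} observed that the plane also becomes paradoxical if its translations are combined with $\SL_2(\Z)$. The analytic counterpart of this is Rosenblatt's theorem~\cite{Rosenblatt} that $L^\infty(\T^d)$ has a unique $\SL_d(\Z)$-invariant mean.

The uniqueness proofs have two steps. A paradoxical decomposition shows that an invariant finitely additive measure vanishes on null sets, and a spectral gap then identifies it. The first step uses arbitrary subsets of null sets. So it breaks down for measures that are defined only on Borel sets. The resulting question is the \emph{Borel Ruziewicz problem} (see \cite{TW,MarksUnger16}). Dougherty and Foreman~\cite{DF} excluded invariant measures on the $2$-sphere that vanish on all meagre Borel sets. Grabowski, M\'ath\'e and Pikhurko~\cite{GMP} proved uniqueness on the measurable sets with the Baire property for five classical families of actions, and they recorded the Borel problem as open for all five \cite[Section~1.5]{GMP}. Three of these families consist of isometric actions. Here the case of spheres has recently been solved by Slutsky~\cite{Slutsky}; we neither use his result nor claim anything new about isometries. The other two are
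\[
\R^2\rtimes\SL_2(\Z)\curvearrowright\R^2
\qquad\text{and}\qquad
\SL_2(\R)\curvearrowright\R^2\setminus\{0\}.
\]
We solve both cases.

Our terminology follows the work of Kwa\'sniewski, Meyer and Prasad~\cite{KMP}. They organise the open subsets of a dynamical system into a type semigroup of $\N$-valued functions. Invariant measures appear as the \emph{regular} states, those that respect approximation of open sets from the inside. Tarski's Theorem opposes states to paradoxical elements, and a separate property, \emph{plain paradoxes}, turns a paradox for a multiple of an element into a paradox for the element itself. We use analogous notions for Borel functions. The difficulty is that no regularity of states may be assumed, and indeed irregular states exist. Our first result locates all of them for groups of toral automorphisms.

A \emph{charge} is a finitely additive function from the Borel sets to $[0,\infty)$. Let $\mu$ denote Lebesgue measure and let $\Rat=\Q^d/\Z^d$ be the set of rational points in~$\T^d$. We call a subgroup $\Gamma\subseteq\SL_d(\Z)$, $d\ge2$, \emph{admissible} if it is finitely generated, leaves no finite union of nonzero proper subspaces of~$\R^d$ invariant, and contains a matrix with a simple eigenvalue that strictly dominates all others in modulus. The last two conditions are known as strong irreducibility and proximality. Examples are $\SL_d(\Z)$ and all finitely generated nonamenable subgroups of $\SL_2(\Z)$.

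\begin{thmx}\label{thmx:torus}
Let $\Gamma\subseteq\SL_d(\Z)$ be admissible. Every $\Gamma$-invariant charge~$m$ on the Borel subsets of~$\T^d$ satisfies
\[
m(A)=c\,\mu(A)+m(A\cap\Rat)
\]
for all Borel sets~$A$, where $c=m(\T^d\setminus\Rat)$.
\end{thmx}

Two special cases were known. For charges that vanish on null sets, this is the uniqueness of the invariant mean on $L^\infty(\T^d)$ (see \cite{Rosenblatt,FurmanShalom}). For countably additive measures, it is the measure classification of Burger~\cite{Burger} for $\SL_d(\Z)$ and of Bourgain--Furman--Lindenstrauss--Mozes~\cite{BFLM} and Benoist--Quint~\cite{BQ} for thin subgroups. Our proof uses the first of these results and the quantitative equidistribution theorem of~\cite{BFLM}.

A \emph{mean} on a locally compact space is a finitely additive function from the Borel sets with compact closure to $[0,\infty)$.

\begin{thmx}\label{thmx:means}
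\leavevmode
\begin{enumerate}
\item\label{it:affine} Let $\Gamma\subseteq\SL_d(\Z)$ be admissible and let $G$ be a group with $\Z^d\rtimes\Gamma\subseteq G\subseteq\R^d\rtimes\SL_d(\Z)$. Every $G$-invariant mean on~$\R^d$ is a multiple of~$\mu$ if and only if $G$ is not contained in $\Q^d\rtimes\SL_d(\Z)$. In particular, uniqueness holds for $\R^2\rtimes\SL_2(\Z)$.
\item\label{it:punctured} Every $\SL_2(\R)$-invariant mean on $\R^2\setminus\{0\}$ is a multiple of~$\mu$.
\end{enumerate}
\end{thmx}

The group $\Q^2\rtimes\SL_2(\Z)$ acts on~$\T^2$ minimally, with a spectral gap and with a unique invariant probability measure. By the failure of uniqueness in~\ref{it:affine}, these properties do not suffice to solve the Borel problem. Some arithmetic information about individual orbits is needed.

Once rational translations are allowed, the paradoxes behind Theorem~\ref{thmx:torus} become plain. This gives a Borel version of von Neumann's theorem.

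\begin{thmx}\label{thmx:equi}
Let $\Gamma\subseteq\SL_d(\Z)$ be admissible and $G=\R^d\rtimes\Gamma$. Let $A\subseteq\R^d$ be a bounded Borel set with nonempty interior. A Borel set~$B$ is $G$-equidecomposable with~$A$ using Borel pieces if and only if $B$ is bounded, $\mu(B)=\mu(A)$, and finitely many $G$-translates of~$B$ cover a nonempty open set.
\end{thmx}

For $\R^2\rtimes\SL_2(\Z)$, this was known with Lebesgue measurable pieces~\cite{GMP}. Borel pieces were obtained by Marks and Unger~\cite{MarksUnger17}, using only translations, for sets whose boundaries have upper Minkowski dimension less than~$d$. Theorem~\ref{thmx:equi} makes no assumption on the boundaries. As in~\cite{GMP}, we start with an equidecomposition modulo null sets and repair it. The new point is that the repair can be done with Borel sets.

It is well known that the Borel Ruziewicz problem reduces to finding Borel paradoxes for null sets (compare~\cite{MarksUnger16}). We get them from \emph{drift functions}, that is, solutions of $Pu\le\theta u+\delta$ for an averaging operator~$P$ and $\theta<1$. Such functions are a standard tool for random walks on homogeneous spaces since the work of Eskin and Margulis~\cite{EM}. We show that a series of finite drift functions with summable constants~$\delta$ can only diverge on a paradoxical set. A spectral gap gives drift functions that are finite almost everywhere, which says nothing about a given null set. We use exponential equidistribution to make them finite at every Diophantine point. A second, explicit series of drift functions takes care of the remaining irrational points.

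Section~\ref{sec:semigroup} introduces the Borel type semigroup and proves the Borel--Cantelli lemma. In Section~\ref{sec:gap}, we construct drift functions for Lipschitz actions with a spectral gap. Section~\ref{sec:torus} applies this to the torus and proves Theorem~\ref{thmx:torus}. Section~\ref{sec:affine} treats affine groups, and Section~\ref{sec:punctured} treats the punctured plane.

\section{The Borel type semigroup}\label{sec:semigroup}

In this section, a group~$G$ acts by Borel automorphisms on a standard Borel space~$Y$. We let $\N=\{0,1,2,\dots\}$.

\subsection{Types and states}

Let $F(Y)$ be the monoid of bounded Borel functions $Y\to\N$, with the action $(gf)(y)=f(g^{-1}y)$. Write $f\sim h$ if there are $f_1,\dots,f_n\in F(Y)$ and $g_1,\dots,g_n\in G$ with $f=\sum f_i$ and $h=\sum g_if_i$. Any two finite decompositions of a function in $F(Y)$ have a common refinement, so $\sim$ is a congruence.

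\begin{definition}
The \emph{Borel type semigroup} is $S(G,Y)=F(Y)/{\sim}$, where $x\le y$ means that $x+z=y$ for some~$z$. We write $[A]$ for the class of~$1_A$.
\end{definition}

Thus $[A]=[B]$ if and only if $A$ and~$B$ are equidecomposable with Borel pieces. The relation~$\le$ is antisymmetric by the Banach--Schr\"oder--Bernstein Theorem (see~\cite{TW}), whose proof only uses translates, complements and countable unions.

We use the language of \cite[Section~2]{KMP}. A nonzero element~$x$ is \emph{paradoxical} if $(n+1)x\le nx$ for some $n\ge1$, and \emph{properly infinite} if $2x\le x$. A monoid has \emph{plain paradoxes} if these two notions agree. An element~$y$ is an \emph{order unit} if every element lies below a multiple of~$y$. A \emph{state} is an additive, order-preserving map to $[0,\infty]$ that sends $0$ to~$0$. Integration identifies the $G$-invariant charges on~$Y$ with the finite states on $S(G,Y)$. A finite state vanishes on all paradoxical elements. Conversely, there is the following extension of Tarski's Theorem, which goes back to R\o rdam.

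\begin{theorem}[{see \cite[Section~2]{KMP}}]\label{thm:Tarski}
Let $y$ be an order unit in a preordered abelian monoid. An element~$x$ satisfies $(n+1)x\le ny$ for some $n\ge1$ if and only if $\nu(x)<1$ for all states~$\nu$ with $\nu(y)=1$.
\end{theorem}

\subsection{A Borel--Cantelli lemma}

A finite family $Q=(g_1,\dots,g_D)$ in~$G$, with repetitions allowed, is \emph{symmetric} if $(g_1^{-1},\dots,g_D^{-1})$ is a rearrangement of it. Its averaging operator is
\[
Pf(y)=P_Qf(y)=\frac1D\sum_{i=1}^Df(g_iy).
\]
The family $Q^n$ of all $D^n$ products of length~$n$ is again symmetric, and its averaging operator is~$P^n$.

\begin{lemma}\label{lem:BC}
Let $Q=(g_1,\dots,g_D)$ be symmetric and $0<\theta<1/2$. Let $A\subseteq Y$ be Borel and put $A'=A\cup\bigcup_ig_iA$. Let $u_k\colon Y\to[0,\infty)$ be Borel functions and $\delta_k\ge0$, for $k\in\N$, such that
\[
Pu_k\le\theta u_k+\delta_k\ \text{ on }A',\qquad
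\sum_k\delta_k<\infty,\qquad
\sum_ku_k=\infty\ \text{ on }A.
\]
Then there are Borel sets $A_1,\dots,A_D\subseteq A$ with
\[
\sum_{i=1}^D1_{A_i}\ge(1-2\theta)D\cdot1_A
\qquad\text{and}\qquad
\sum_{i=1}^D1_{g_iA_i}\le2\theta D\cdot1_{A'}.
\]
\end{lemma}

\begin{proof}
Choose $c>0$ with $\sum\delta_k\le\theta c$. For $t\in[0,\infty)$, let
\[
U_t=\sum_{k\in\N}\min\{1,(t-k)_+\}\,u_k .
\]
This is a finite sum of finite functions. So $t\mapsto U_t(y)$ is continuous and nondecreasing for every~$y$, and $U_0=0$. Moreover, $PU_t\le\theta U_t+\theta c$ on~$A'$. Define
\[
\tau(y)=\inf\{t:U_t(y)\ge c\}\in(0,\infty].
\]
By continuity, $\tau(y)\le t$ if and only if $U_t(y)\ge c$, so $\tau$ is Borel. Also by continuity, $U_t(y)\le c$ for all finite $t\le\tau(y)$. The function~$\tau$ is finite on~$A$.

Let $y\in A'$ and let $t\le\tau(y)$ be finite. Then $PU_t(y)\le2\theta c$, and Markov's inequality gives
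\begin{equation}\label{eq:few}
\abs{\{i:\tau(g_iy)\le t\}}=\abs{\{i:U_t(g_iy)\ge c\}}\le2\theta D.
\end{equation}
Put $A_i=\{x\in A:\tau(g_ix)>\tau(x)\}$. The first assertion is~\eqref{eq:few} for $y\in A$ and $t=\tau(y)$. For the second, suppose that $I=\{i:y\in g_iA_i\}$ is nonempty. Then $y\in A'$, and $t=\max_{i\in I}\tau(g_i^{-1}y)$ is finite and less than~$\tau(y)$. Since $Q$ is symmetric, \eqref{eq:few} implies $\abs I\le2\theta D$.
\end{proof}

\begin{proposition}\label{prop:paradox}
Let $Q$ be a symmetric family and $0<\theta<1$. There is an integer $D\ge1$, depending only on~$\theta$ and the size of~$Q$, with the following property. Let $N\subseteq Y$ be an invariant Borel set. Suppose that there are Borel functions $u_k\colon N\to[0,\infty)$ and $\delta_k\ge0$ with
\[
Pu_k\le\theta u_k+\delta_k,\qquad\sum_k\delta_k<\infty,\qquad\sum_ku_k=\infty
\]
everywhere on~$N$. Then $2D[N]\le D[N]$.
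\end{proposition}

\begin{proof}
Choose $n$ with $\theta^n\le1/8$ and let $D$ be the size of~$Q^n$. By induction, $P^nu_k\le u_k/8+\delta_k/(1-\theta)$. Apply Lemma~\ref{lem:BC} to the family~$Q^n$ and the action on~$N$, with $A=A'=N$ and with $1/8$ in place of~$\theta$. Multiplying both inequalities by~$4$ gives $3D[N]\le4\sum[A_i]=4\sum[g_iA_i]\le D[N]$.
\end{proof}

\section{Drift functions from a spectral gap}\label{sec:gap}

For a bounded Lipschitz function~$f$ on a metric space, let $\Lip(f)$ be its Lipschitz constant and $\norm f_\Lip=\norm f_\infty+\Lip(f)$. We first encode a null set by the increments of inner approximations of its neighbourhoods.

\begin{lemma}\label{lem:series}
Let $\mu$ be an outer regular Borel measure on a metric space~$X$. Let $N$ be a null set contained in an open set~$O$. There are bounded Lipschitz functions $h_k\ge0$, $k\in\N$, that vanish outside~$O$, such that $\sum\norm{h_k}_2<\infty$ and $\sum h_k=\infty$ on~$N$.
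\end{lemma}

\begin{proof}
Choose open sets $N\subseteq O_l\subseteq O$ with $\mu(O_l)\le4^{-l}$ for $l\in\N$. The Lipschitz functions $\min\{1,n\operatorname{dist}(\cdot,X\setminus O_l)\}$ increase to $1_{O_l}$ as $n\to\infty$. So there are Lipschitz functions $0=\psi_{l,0}\le\psi_{l,1}\le\dotsb$ with pointwise limit~$1_{O_l}$ and $\norm{1_{O_l}-\psi_{l,i}}_2\le2^{-l-i}$. Let $(h_k)$ enumerate the differences $\psi_{l,i+1}-\psi_{l,i}$. Then $\sum\norm{h_k}_2\le4$ and $\sum h_k=\sum1_{O_l}$.
\end{proof}

For the rest of this section, $X$ is a compact metric space with a Borel probability measure~$\mu$. A group~$\Gamma$ acts on it by measure-preserving homeomorphisms, and $Q$ is a symmetric family in~$\Gamma$. We assume that the members of~$Q$ are $L$-Lipschitz for some $L\ge1$ and that there is $0<\rho<1$ with
\begin{equation}\label{eq:gap}
\norm[\Big]{Pf-\int f\diff\mu}_2\le\rho\norm f_2\qquad\text{for all }f\in L^2(X,\mu).
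\end{equation}

\begin{definition}
Let $c>0$. A point $x\in X$ is \emph{$c$-generic} if there is $n_x\in\N$ such that
\[
\abs[\Big]{P^nf(x)-\int f\diff\mu}\le\e^{-cn}\norm f_\Lip
\]
for all $n\ge n_x$ and all Lipschitz functions~$f$.
\end{definition}

No bound on~$n_x$ is required, and $c$ may be very small compared to $\log L$.

\begin{proposition}\label{prop:drift}
For every $c>0$ there are $0<\theta<1$ and $b>0$ such that the following holds. For each Lipschitz function $f\ge0$, there is a Borel function $u\colon X\to[0,\infty]$ with
\[
u\ge f\qquad\text{and}\qquad Pu\le\theta u+b\norm f_2
\]
that is finite at every $c$-generic point.
\end{proposition}

\begin{proof}
Choose an integer $a\ge1$ with $L\e^{-ca}\le\rho$, and then $\theta$ with $\rho^{1/(a+1)}<\theta<1$. In particular, $\rho<\theta$. Define nonnegative Lipschitz functions by
\[
f_0=f,\qquad f_{j+1}=\theta^{-1}\Bigl(Pf_j-\int f_j\diff\mu\Bigr)_+ .
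\]
The estimate~\eqref{eq:gap} and the Lipschitz bound for~$Q$ give
\begin{equation}\label{eq:norms}
\int f_j\diff\mu\le\norm{f_j}_2\le(\rho/\theta)^j\norm f_2,
\qquad
\norm{f_j}_\Lip\le(L/\theta)^j\norm f_\Lip.
\end{equation}
Let $u=\sum_jf_j$. Summing the inequalities $Pf_j\le\theta f_{j+1}+\int f_j\diff\mu$ shows that $Pu\le\theta u+b\norm f_2$ with $b=(1-\rho/\theta)^{-1}$.

Now let $x$ be $c$-generic. Given $l\in\N$, put $j=\lfloor l/(a+1)\rfloor$ and $n=l-j$, so that $n\ge aj$. Since $f_{i+1}\le\theta^{-1}Pf_i$ for all~$i$, we have $f_l\le\theta^{-n}P^nf_j$. If $l$ is large, then $n\ge n_x$, and~\eqref{eq:norms} yields
\begin{align*}
f_l(x)&\le\theta^{-n}\Bigl(\int f_j\diff\mu+\e^{-cn}\norm{f_j}_\Lip\Bigr)\\
&\le\theta^{-l}\bigl(\rho^j\norm f_2+(L\e^{-ca})^j\norm f_\Lip\bigr)
\le\rho^{-1}\biggl(\frac{\rho^{1/(a+1)}}{\theta}\biggr)^{l}\bigl(\norm f_2+\norm f_\Lip\bigr).
\end{align*}
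This is summable in~$l$. Hence $u(x)<\infty$.
\end{proof}

\begin{theorem}\label{thm:generic}
For every $c>0$, there is $D\ge1$ such that $2D[N]\le D[N]$ in $S(\Gamma,X)$ for all invariant Borel null sets~$N$ that consist of $c$-generic points.
\end{theorem}

\begin{proof}
Take functions~$h_k$ for~$N$ as in Lemma~\ref{lem:series}, and let $u_k\ge h_k$ be given by Proposition~\ref{prop:drift}. Each~$u_k$ is finite on~$N$. So Proposition~\ref{prop:paradox} applies with $\delta_k=b\norm{h_k}_2$. The constant~$\theta$, and hence~$D$, does not depend on~$N$.
\end{proof}

\section{Invariant charges on the torus}\label{sec:torus}

We now fix an admissible group $\Gamma\subseteq\SL_d(\Z)$. Let $\Omega=\T^d\setminus\Rat$ be the set of irrational points. We write $\norm v$ for the Euclidean norm on~$\R^d$ and $\abs x$ for the distance from $x\in\T^d$ to~$0$. For $a\in\Z^d$, let $e_a(x)=\e^{2\pi\mathrm i\langle a,x\rangle}$.

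\subsection{The random walk}

The following lemma is standard (see \cite{EM,FurmanShalom}). We derive it from Furstenberg's Theorem to fix the constants.

\begin{lemma}\label{lem:walk}
There are a symmetric family~$Q$ generating~$\Gamma$ and $s,\rho\in(0,1)$ such that
\begin{equation}\label{eq:contraction}
\frac1{\abs Q}\sum_{g\in Q}\norm{gv}^{-s}\le\rho\norm v^{-s}\qquad\text{for all }v\in\R^d\setminus\{0\},
\end{equation}
and such that~\eqref{eq:gap} holds on~$\T^d$.
\end{lemma}

\begin{proof}
Let $Q_0$ be a symmetric generating family that contains the identity. The group~$\Gamma$ is strongly irreducible and unbounded. By Furstenberg's Theorem (see \cite{Furstenberg} and \cite[Chapter~III]{BL}), the average of $n^{-1}\log(\norm{gv}/\norm v)$ over $g\in Q_0^n$ therefore converges to a positive number, uniformly in $v\ne0$. The same applies to the transposed group. Choose $Q=Q_0^n$ so that the averages of $\log(\norm{gv}/\norm v)$ and of $\log(\norm{g^{\mathsf t}v}/\norm v)$ over~$Q$ are at least~$1$ for all $v\neq0$.

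Let $L=\max_{g\in Q}\norm g$. These logarithms have modulus at most $\log L$, and $\log L\ge1$. Put $s=1/(2\log^2L)$. Since $\e^{-y}\le1-y+y^2$ for $\abs y\le1$, we get~\eqref{eq:contraction} with $\rho=1-s+s^2\log^2L=1-s/2$. The same inequality holds for the transposes.

The operator~$P$ sends $e_a$ to the average of the characters $e_{g^{\mathsf t}a}$. So its matrix in the basis $(e_a)_{a\ne0}$ is symmetric with nonnegative entries. The Schur test with the weight $\norm a^{-s}$ bounds the norm of this matrix by~$\rho$. This is~\eqref{eq:gap}.
\end{proof}

We keep $Q$, $s$, $\rho$ and $L=\max_{g\in Q}\norm g$ fixed. The members of~$Q$ are $L$-Lipschitz on~$\T^d$. The next theorem is a special case of the main result of Bourgain, Furman, Lindenstrauss and Mozes, applied to the uniform distribution on~$Q$.

\begin{theorem}[{\cite[Theorem~A]{BFLM}}]\label{thm:BFLM}
There are $\lambda,C>0$ with the following property. Let $x\in\T^d$, $a\in\Z^d\setminus\{0\}$, $0<t<1/2$ and $n>C\log(2\norm a/t)$. If $\abs{P^ne_a(x)}>2t$, then there are $p\in\Z^d$ and an integer $1\le q<(2\norm a/t)^C$ with $\abs{x-p/q}<\e^{-\lambda n}$.
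\end{theorem}

\subsection{Null sets of irrational points}

For $q\ge1$ and $x\in\Omega$, let
\[
w_q(x)=q^{-2}\abs{qx}^{-s}<\infty,
\qquad\text{and put}\qquad
E=\Bigl\{x\in\Omega:\sum_{q\ge1}w_q(x)=\infty\Bigr\}.
\]
The set~$E$ is Borel. It is $\Gamma$-invariant because $L^{-s}\le w_q(gx)/w_q(x)\le L^s$ for $g\in Q$.

\begin{lemma}\label{lem:Liouville}
We have $Pw_q\le\rho w_q+(2L^2)^sq^{-2}$ on~$\Omega$.
\end{lemma}

\begin{proof}
Multiplication by~$q$ commutes with~$\Gamma$ and preserves~$\Omega$, so it suffices to treat $q=1$. If $\abs x<1/(2L)$, lift~$x$ to $v\in\R^d$ with $\norm v=\abs x$. Then $\abs{gx}=\norm{gv}$ for all $g\in Q$, and~\eqref{eq:contraction} gives $Pw_1(x)\le\rho w_1(x)$. Otherwise, $\abs{gx}\ge\abs x/L\ge1/(2L^2)$ for all $g\in Q$, so $Pw_1(x)\le(2L^2)^s$.
\end{proof}

\begin{lemma}\label{lem:Diophantine}
There is $c>0$ such that all points of $\Omega\setminus E$ are $c$-generic.
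\end{lemma}

\begin{proof}
Choose $\eta>0$ with $2\eta C<1$ and $2\eta C(1+2/s)<\lambda$. Let $x\in\Omega\setminus E$ and $W=\sum_qw_q(x)$. Then $\abs{qx}\ge(Wq^2)^{-1/s}$ for all $q\ge1$. We claim that, for all sufficiently large~$n$,
\begin{equation}\label{eq:Fourier}
\abs{P^ne_a(x)}\le2\e^{-\eta n}\qquad\text{whenever }0<\norm a\le\e^{\eta n}.
\end{equation}
Suppose that this fails for some large~$n$ and some~$a$. Theorem~\ref{thm:BFLM} applies with $t=\e^{-\eta n}$ because $2\eta C<1$. It gives $q<(2\e^{2\eta n})^C$ with $\abs{qx}\le q\e^{-\lambda n}$. Hence
\[
\e^{\lambda n}\le W^{1/s}q^{1+2/s}\le W^{1/s}(2\e^{2\eta n})^{C(1+2/s)}.
\]
By the choice of~$\eta$, this bounds~$n$ in terms of~$W$. The claim follows.

Let $f$ be Lipschitz, $M=\lfloor\e^{\eta n/(2d)}\rfloor$, and let $f_M$ be the convolution of~$f$ with the product of $d$ Fej\'er kernels of degree~$M$. Then $\norm{f-f_M}_\infty\le C_dM^{-1/2}\Lip(f)$ for a constant~$C_d$. The trigonometric polynomial~$f_M$ has constant term $\int f\diff\mu$. Its coefficients are bounded by $\norm f_\infty$, and its frequencies lie in $[-M,M]^d$. For large~$n$, \eqref{eq:Fourier} applies to all its nonzero frequencies, so
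\[
\abs[\Big]{P^nf(x)-\int f\diff\mu}\le2(2M+1)^d\e^{-\eta n}\norm f_\infty+C_dM^{-1/2}\Lip(f).
\]
This is at most $\e^{-\eta n/(8d)}\norm f_\Lip$ once $n$ exceeds a threshold that does not depend on~$f$. So $c=\eta/(8d)$ works.
\end{proof}

\begin{theorem}\label{thm:null}
There is an integer $D\ge1$ such that $2D[N]\le D[N]$ in $S(\Gamma,\T^d)$ for every $\Gamma$-invariant Borel null set $N\subseteq\Omega$.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:paradox} and Lemma~\ref{lem:Liouville} give $D_1$ with $2D_1[N\cap E]\le D_1[N\cap E]$. Theorem~\ref{thm:generic} and Lemma~\ref{lem:Diophantine} give $D_2$ with $2D_2[N\setminus E]\le D_2[N\setminus E]$. Neither number depends on~$N$. Take $D=D_1D_2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:torus}]
The formula $m'(A)=m(A\cap\Omega)$ defines an invariant charge. If $A$ is a Borel null set, then $N=\Gamma A\cap\Omega$ is an invariant Borel null set. Theorem~\ref{thm:null} gives $2D\,m(N)\le D\,m(N)$. So $m'(A)\le m(N)=0$. Therefore, integration against~$m'$ is an invariant positive functional on $L^\infty(\T^d,\mu)$. For a probability measure preserving action of a countable group with a spectral gap, every such functional is a multiple of the integral (see \cite{Rosenblatt,Schmidt}). Thus $m'=m(\Omega)\mu$ by Lemma~\ref{lem:walk}.
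\end{proof}

We may rephrase these results as a dichotomy for type semigroups.

\begin{corollary}\label{cor:dichotomy}
Let $Z\subseteq\Omega$ be a nonempty $\Gamma$-invariant Borel set. Exactly one of the following holds.
\begin{enumerate}
\item $Z$ is null and $D[Z]$ is properly infinite in $S(\Gamma,Z)$.
\item $Z$ is conull and $\mu$ gives the only state on $S(\Gamma,Z)$ with value~$1$ at~$[Z]$.
\end{enumerate}
In the second case, if $A,B\subseteq Z$ are Borel, $[B]$ is an order unit and $\mu(A)<\mu(B)$, then $(n+1)[A]\le n[B]$ for some $n\ge1$.
\end{corollary}

\begin{proof}
By~\eqref{eq:gap}, $Z$ is null or conull. The relation in Theorem~\ref{thm:null} restricts to the invariant set~$Z$. A state that is finite on an order unit is finite everywhere, so it comes from an invariant charge on~$Z$. Now use Theorems \ref{thmx:torus} and~\ref{thm:Tarski}.
\end{proof}

\begin{example}\label{exa:exotic}
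The second summand in Theorem~\ref{thmx:torus} need not be countably additive. For a free ultrafilter~$\omega$ on~$\N$ and a bounded set $A\subseteq\R^d$, let
\[
\kappa_\omega(A)=\lim_{n\to\omega}\,(n!)^{-d}\,\abs[\big]{A\cap\tfrac1{n!}\Z^d}.
\]
Each element of $\Q^d\rtimes\SL_d(\Z)$ preserves $\frac1{n!}\Z^d$ for all large~$n$. So $\kappa_\omega$ is an invariant mean for this group. It agrees with~$\mu$ on cubes but is concentrated on~$\Q^d$. On the torus, it gives an invariant probability charge that is concentrated on~$\Rat$ and vanishes on finite sets.
\end{example}

\begin{remark}
For $d=2$, the conclusion of Theorem~\ref{thmx:torus} holds for a subgroup of $\SL_2(\Z)$ if and only if the subgroup is nonamenable. Indeed, a nonamenable subgroup contains a free group of rank two, which is admissible. An amenable one preserves a probability charge on the orbit of any irrational point.
\end{remark}

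\begin{remark}
The classification in \cite{BFLM,BQ} covers stationary measures as well. This does not carry over to charges. For $x\in\Omega$, the charge $m(A)=\lim_{n\to\omega}n^{-1}\sum_{j<n}P^j1_A(x)$ is stationary and concentrated on the countable set~$\Gamma x$.
\end{remark}

\section{Affine groups and plain paradoxes}\label{sec:affine}

We continue with an admissible group~$\Gamma$ and identify $\T^d$ with $[0,1)^d$ as a Borel space. Under this identification, the map on~$\T^d$ induced by $g\in\R^d\rtimes\SL_d(\Z)$ agrees with elements of the coset $\Z^dg$ on the parts of a finite Borel partition.

\begin{proof}[Proof of Theorem~\ref{thmx:means}.\ref{it:affine}]
If $G\subseteq\Q^d\rtimes\SL_d(\Z)$, then uniqueness fails by Example~\ref{exa:exotic}. Otherwise, some $g\in G$ has a translation part $v\notin\Q^d$. Let $\kappa$ be a $G$-invariant mean. Its restriction to $[0,1)^d$ is a $G$-invariant charge~$m$ on~$\T^d$. The set $g\Rat=\Rat+v$ is a countable subset of~$\Omega$, so Theorem~\ref{thmx:torus} gives $m(\Rat)=m(g\Rat)=0$. By the same theorem, $m$ is a multiple of~$\mu$. Then so is~$\kappa$, by $\Z^d$-invariance.
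\end{proof}

We turn to equidecompositions. Let $H=\T^d\rtimes\Gamma$, and let $\Lambda=\Rat\rtimes\Gamma$ be its countable subgroup of maps with rational translation part. From now on, types are taken in $S(H,\T^d)$. We must remove the factor~$D$ from Theorem~\ref{thm:null}. This is possible because $D$ does not depend on~$N$ and the torus covers itself equivariantly with arbitrarily many sheets.

\begin{proposition}\label{prop:plain}
Let $N\subseteq\Omega$ be a $\Lambda$-invariant Borel null set and let $O\subseteq\T^d$ be open and nonempty. Then $n[N]\le[N\cap O]$ for all $n\in\N$. In particular, $[N]$ is properly infinite if $N\neq\emptyset$.
\end{proposition}

\begin{proof}
Let $D$ be as in Theorem~\ref{thm:null}. For $q\ge1$, let $K=q^{-1}\Z^d/\Z^d$ and $F=[0,1/q)^d$. The $q^d$ sets $F+w$ for $w\in K$ partition~$\T^d$. Fix~$q$ so large that at least~$D$ of them lie in~$O$. Put $z=[N\cap F]$. Since $N$ is $K$-invariant,
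\begin{equation}\label{eq:divide}
[N]=q^dz\qquad\text{and}\qquad Dz\le[N\cap O].
\end{equation}

Let $\sigma\colon\T^d\to F$ be the Borel bijection with $q\sigma(x)=x$. For $g\in\Gamma$, the Borel function $x\mapsto\sigma(gx)-g\sigma(x)$ takes values in the finite group~$K$. Splitting a Borel set~$A$ according to these values shows that $[\sigma(gA)]=[\sigma(A)]$. So there is a monoid homomorphism
\[
S(\Gamma,\T^d)\to S(H,\T^d),\qquad[A]\mapsto[\sigma(A)].
\]
The set $\sigma^{-1}(N)$ is equal to $\{qx:x\in N\}$ because $N$ is $K$-invariant. It is a $\Gamma$-invariant Borel null subset of~$\Omega$, and the homomorphism sends its class to~$z$. Theorem~\ref{thm:null} therefore gives $2Dz\le Dz$. By iteration, every multiple of~$z$ lies below~$Dz$. Now the assertion follows from~\eqref{eq:divide}.
\end{proof}

We call a Borel set $A\subseteq\T^d$ \emph{covering} if finitely many $H$-translates of~$A$ cover~$\T^d$. Every Borel set with nonempty interior is covering.

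\begin{corollary}\label{cor:absorb}
If $A$ is covering and $N$ is a Borel null set, then $[A]+[N]=[A]$.
\end{corollary}

\begin{proof}
Write $\T^d=\bigcup_{j=1}^kh_jA$ with distinct $h_j\in H$. Two distinct affine maps agree only on a closed, nowhere dense set. So there is a nonempty open set~$O$ for which the sets $h_j^{-1}O$ are pairwise disjoint. Partition~$O$ into Borel sets $O_j\subseteq h_jA$. The sets $h_j^{-1}O_j$ are disjoint subsets of~$A$, so $[O]\le[A]$. Thus it suffices to prove $[O]+[N]=[O]$.

Pick $v\in\Omega$ and let $N'$ be the $\Lambda$-saturation of $(N\cap\Omega)\cup(\Rat+v)$. This is a Borel null subset of~$\Omega$. Translating $N\cap\Rat$ by~$v$ shows that $[N]\le2[N']$. By Proposition~\ref{prop:plain},
\[
[O]+[N]\le[O\setminus N']+3[N']\le[O\setminus N']+[N'\cap O]=[O].
\]
Equality follows because the order is antisymmetric.
\end{proof}

To equidecompose sets modulo null sets, we use a theorem of Grabowski, M\'ath\'e and Pikhurko, which rests on the matching theorem of Lyons and Nazarov~\cite{LN}. We state it for the action of~$H$. A measurable set~$A$ of positive measure is a \emph{domain of expansion} if for every $\eta>0$ there is a finite set $R\subseteq H$ with
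\[
\mu(RY\cap A)\ge\min\{(1-\eta)\mu(A),\,\mu(Y)/\eta\}\qquad\text{for all measurable }Y\subseteq A.
\]

\begin{theorem}[{\cite[Theorem~1.6(i)]{GMP}}]\label{thm:GMP}
Let $A$ be a domain of expansion and $B$ a measurable set with $\mu(A)=\mu(B)$. Suppose that each of these sets is covered, up to a null set, by finitely many translates of the other. Then there are null sets $N_A$ and~$N_B$ such that $A\setminus N_A$ and $B\setminus N_B$ are equidecomposable with Borel pieces.
\end{theorem}

\begin{theorem}\label{thm:torus_equi}
Two covering Borel sets $A,B\subseteq\T^d$ satisfy $[A]=[B]$ if and only if $\mu(A)=\mu(B)$.
\end{theorem}

\begin{proof}
Equality of measures is clearly necessary. For the converse, we first recall why $A$ is a domain of expansion (compare~\cite{GMP}). Let $\T^d=\bigcup_{j=1}^kh_jA$ and $R=Q^n\cup\bigcup_jh_j^{-1}Q^n$. Let $Y\subseteq A$ have positive measure and put $Z=Q^nY$. The function $P^n1_Y$ vanishes outside~$Z$ and has integral~$\mu(Y)$. By the Cauchy--Schwarz inequality and~\eqref{eq:gap},
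\[
\mu(Y)^2\le\mu(Z)\norm{P^n1_Y}_2^2\le\mu(Z)\bigl(\mu(Y)^2+\rho^{2n}\mu(Y)\bigr).
\]
If $\mu(Y)\le\rho^n$, this gives $\mu(RY\cap A)\ge\mu(Z)/k\ge\mu(Y)/(2k\rho^n)$. Otherwise, it gives $\mu(Z)\ge1-\rho^n$, so $\mu(RY\cap A)\ge\mu(A)-\rho^n$. Hence $R$ has the required property for large~$n$.

If $\mu(A)=\mu(B)$, Theorem~\ref{thm:GMP} now provides Borel null sets $N_A\subseteq A$ and $N_B\subseteq B$ with $[A\setminus N_A]=[B\setminus N_B]$. By Corollary~\ref{cor:absorb},
\[
[A]=[A]+[N_B]=[A\setminus N_A]+[N_A]+[N_B]=[B]+[N_A]=[B].\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:equi}]
The conditions on~$B$ are clearly necessary. Assume that they hold. Translations and homotheties normalise~$G$, so we may assume that $A,B\subseteq[0,1)^d$. Viewed in~$\T^d$, both sets are covering. So they are $H$-equidecomposable with Borel pieces by Theorem~\ref{thm:torus_equi}. After subdividing the pieces, this is a $G$-equidecomposition in~$\R^d$, by the observation at the beginning of this section.
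\end{proof}

\begin{remark}
Proposition~\ref{prop:plain} uses rational translations. We do not know whether Theorem~\ref{thm:null} holds with $D=1$ for the group~$\Gamma$ alone.
\end{remark}

\section{The punctured plane}\label{sec:punctured}

The group $\SL_2(\R)$ contains elements close to the identity, and these hardly distort distances. This allows us to replace equidistribution by an interpolation inequality. The spectral input is the following case of the restricted spectral gap theorem of Boutonnet, Ioana and Salehi Golsefidy.

\begin{theorem}[{\cite[Corollary~C]{BISG}}]\label{thm:BISG}
Let $B\subseteq\R^2\setminus\{0\}$ be compact and let $U$ be a symmetric neighbourhood of the identity in $\SL_2(\R)$. There are a symmetric family~$T$ in $U\cap\SL_2(\Q)$ and a finite-dimensional subspace $V\subseteq L^2(B)$ such that $\norm{P_Tf}_2\le\frac12\norm f_2$ for all $f\in L^2(B)$ orthogonal to~$V$.
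\end{theorem}

Fix $r>1$ and consider the annuli $C_j=\{x\in\R^2:2^{-j}r^{-1}\le\norm x\le2^jr\}$ for $j\in\N$. If $g\in\SL_2(\R)$ and $\norm g\le2$, then $\norm{g^{-1}}\le2$ and $gC_j\subseteq C_{j+1}$.

\begin{proposition}\label{prop:local}
Let $0<\theta<1/2$. There are $b>0$ and a symmetric family~$Q$ in $\SL_2(\Q)$, whose members have norm at most~$2$, with the following property. For each Lipschitz function $f\ge0$ on~$\R^2$ supported in~$C_2$, there is a bounded Borel function $u\ge f$ with $P_Qu\le\theta u+b\norm f_2$ on~$C_1$.
\end{proposition}

\begin{proof}
Let $\varphi\colon\R^2\to[0,1]$ be Lipschitz, equal to~$1$ on~$C_1$ and supported in~$C_2$. Put $L=2+\Lip(\varphi)$. Choose $0<\rho<\theta^2/L$ and $n\ge1$ with $2^{-n}<\rho$. Apply Theorem~\ref{thm:BISG} to $B=C_3$ and $U=\{g:\norm g\le2^{1/n}\}$, and let $Q=T^n$ and $P=P_Q$.

Write $\chi_j$ for the operator of multiplication by~$1_{C_j}$. The operator $P_T\chi_3$ is a finite rank perturbation of an operator of norm at most~$1/2$. Considering supports shows that $P\chi_2=(P_T\chi_3)^n\chi_2$. So $P\chi_2$ is a finite rank perturbation of an operator of norm at most~$2^{-n}$. Since bounded functions are dense in~$L^2$, we may write $P\chi_2=R+K$ with $\norm R\le\rho$ and $\norm{Kh}_\infty\le b_0\norm h_2$ for some $b_0>0$ and all $h\in L^2$. Consequently,
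\[
\norm[\big]{(Ph-b_0\norm h_2)_+}_2\le\rho\norm h_2\qquad\text{for all real }h\in L^2(C_2).
\]

Define $f_0=f$ and $f_{j+1}=\theta^{-1}\varphi\cdot(Pf_j-b_0\norm{f_j}_2)_+$. These functions are nonnegative and supported in~$C_2$, and they satisfy
\[
\norm{f_j}_2\le(\rho/\theta)^j\norm f_2,\qquad\norm{f_j}_\Lip\le(L/\theta)^j\norm f_\Lip.
\]
A compactly supported Lipschitz function $h\ge0$ with maximum $M>0$ is at least $M/2$ on a disc of radius $M/(2\Lip(h))$. This implies $\norm h_\infty^2\le3\norm h_2\Lip(h)$. Hence
\[
\norm{f_j}_\infty^2\le3(\rho L/\theta^2)^j\norm f_2\norm f_\Lip,
\]
and $u=\sum f_j$ converges uniformly. On~$C_1$, we have $Pf_j\le\theta f_{j+1}+b_0\norm{f_j}_2$. Summing over~$j$ gives the assertion with $b=b_0(1-\rho/\theta)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmx:means}.\ref{it:punctured}]
Let $m$ be an invariant mean and let $N\subseteq\R^2\setminus\{0\}$ be an $\SL_2(\Q)$-invariant Borel null set. Put $A=N\cap C_0$. All orbits of $\SL_2(\Q)$ in the punctured plane are dense. So $C_1$ is covered by finitely many $\SL_2(\Q)$-translates of~$C_0$, say~$l$ of them. Since $N$ is invariant, $m(N\cap C_1)\le l\,m(A)$. Choose $\theta>0$ with $2\theta l<1-2\theta$, and let $Q$ and~$b$ be as in Proposition~\ref{prop:local}.

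Lemma~\ref{lem:series} gives Lipschitz functions $h_k\ge0$ supported in~$C_1$ with $\sum\norm{h_k}_2<\infty$ and $\sum h_k=\infty$ on~$A$. Let $u_k\ge h_k$ be given by Proposition~\ref{prop:local}. The set~$A'$ in Lemma~\ref{lem:BC} is contained in $N\cap C_1$. So that lemma applies with $\delta_k=b\norm{h_k}_2$. Integrating its two inequalities against~$m$ gives
\[
(1-2\theta)\,m(A)\le2\theta\,m(N\cap C_1)\le2\theta l\,m(A).
\]
Thus $m(A)=0$. Since $r$ was arbitrary and $\SL_2(\Q)$ is countable, $m$ vanishes on all Borel null sets with compact closure in the punctured plane.

It follows that $m$ extends to an invariant finitely additive function on the Lebesgue measurable sets with compact closure, by passing to Borel subsets of full measure. By \cite[Theorem~1.14]{GMP}, every invariant finitely additive function with values in $[0,\infty)$ on the measurable sets with compact closure and the Baire property is a multiple of~$\mu$. Hence so is~$m$.
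\end{proof}

\end{document}
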